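\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,url}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{conj}{Conjecture}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\PL}{\mathbb{P}^1(\mathbb{F}_r)}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{On primitive roots of the form $x^2+1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
In 2014 Z.-W. Sun conjectured that every prime $p$ has a primitive root $g<p$ of the form $x^2+1$. We prove this for all sufficiently large $p$. In fact $x$ can be taken below $\exp((\log\log p)^{721})$, whereas Weil's bound gives only $p^{1/2+o(1)}$. The proof uses the recent zero-free half-plane for Dirichlet $L$-functions.
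\end{abstract}

\section{Introduction}

Let $p$ be a large prime and let $x(p)$ be the least positive integer $x$ for which $x^2+1$ is a primitive root modulo $p$. Sun~\cite[Conj.~3.1(i)]{Sun} conjectured that every prime $p$ has a primitive root $g<p$ with $g-1$ a square, so that $x(p)<\sqrt p$. Greathouse has verified this for $p<10^{10}$; see~\cite{Sun}.

When $x$ may run over the whole field, primitive values of quadratic polynomials are well understood: see Booker, Cohen, Sutherland and Trudgian~\cite{BCST}. Weil's bound and completion of sums give
\begin{equation}\label{weil}
x(p)\le p^{1/2+o(1)},
\end{equation}
which just misses the conjecture. We know of no earlier improvement of the exponent in~\eqref{weil} that holds for all large $p$, even under the Generalised Riemann Hypothesis. Our object is to prove

\begin{thm}\label{main}
There is a constant $p_0$ such that $x(p)\le\exp((\log\log p)^{721})$ for every prime $p>p_0$. In particular, every sufficiently large prime $p$ has a primitive root $g<p$ of the form $x^2+1$.
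\end{thm}

We have not computed $p_0$, so finitely many cases of Sun's conjecture remain open. Nor have we tried to reduce the number $721$. Theorem~\ref{main} follows by a sieve from

\begin{thm}\label{weights}
For every large prime $p$ there are weights $\nu(x)\ge0$, supported on the positive integers $x\le\exp((\log\log p)^{721})$, with the following properties.
\begin{itemize}
\item[(a)] If $\chi$ is a character modulo $p$ of order greater than $2$, then
\[
\Bigl|\sum_x\nu(x)\chi(x^2+1)\Bigr|\le\exp\bigl(-(\log\log p)^{3/2}\bigr).
\]
\item[(b)] The total weight of those $x$ for which $x^2+1$ is a quadratic non-residue exceeds a positive absolute constant.
\end{itemize}
\end{thm}

The weights count edges in a graph on the Gaussian integers. The use of such graphs for correlations of multiplicative functions is due to Tao~\cite{Tao}. Helfgott and Radziwi{\l}{\l}~\cite{HR} studied them through traces of high powers, and Pilatte~\cite{Pil} allowed composite steps. We follow the strategy of~\cite{OAgraph}, of which Walsh~\cite[\S1.2]{Walsh} gives an account: use vertices with unusually many prime factors, compare with a model in which primes are drawn independently, and release a few primes from their divisibility conditions. See also~\cite{OApd} for a version on lattice vectors. We prove the version that we need in full. The deepest result that we quote is the zero-free half-plane of the preprint~\cite{OAzero}.

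Sections~\ref{equi} and~\ref{expr} set up the graph, and Section~\ref{comp} compares it with denser graphs. The two parts of Theorem~\ref{weights} are proved in Sections~\ref{dense} and~\ref{quad}, and Theorem~\ref{main} in Section~\ref{sieve}.

\section{Notation and equidistribution estimates}\label{equi}

Throughout, $p$ is large and $c$ is a positive absolute constant, not always the same. Put
\[
k=\lceil(\log\log p)^3\rceil,\quad M=k^{40},\quad j=2Mk^3,\quad V=k^{10k},\quad y=e^{k^3},\quad H=(2y)^M,\quad X=e^{M^6}.
\]
Thus $V$, $\log p$ and $\log X$ are $y^{o(1)}$, while $H=X^{o(1)}$ and $X=p^{o(1)}$. The letter $N$ denotes a number in $[X/H,X]$, and $r$ denotes a prime. We quote two results on primes.

\begin{lem}[{\cite[Thm.~1.1]{OAzero}}]\label{zero}
No Dirichlet $L$-function vanishes in $\Re s>7/8$. Hence, by the explicit formula, for $\chi$ modulo $q$ and $t\ge2$,
\[
\sum_{r\le t}\chi(r)\log r=t\,\one[\chi\text{ principal}]+O\bigl(t^{7/8}\log^2(qt)\bigr).
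\]
\end{lem}

\begin{lem}[{\cite[Lemma~3.4]{JT}}]\label{hecke}
If $2\le Z\le Z'\le2Z$ and $0<|m|\le\exp((\log Z)^{10/9})$, then, with $\varpi$ running over Gaussian primes up to units,
\[
\sum_{Z<|\varpi|^2\le Z'}|\varpi|^{-2}e^{4im\arg\varpi}\ll\exp\bigl(-(\log Z)^{1/10}\bigr).
\]
\end{lem}

Let $\cP$ be the set of primes $r\equiv1\pmod4$ in $(y,2y]$. For each $r\in\cP$ fix a Gaussian prime $\pi_r$ of norm $r$, and write $P(z)=\{r\in\cP:\pi_r\mid z\}$. For $D\subseteq\cP$ let $d_D$ be the product of its members. Put
\[
L=\sum_{r\in\cP}\frac1r\sim\frac{\log2}{2k^3},\qquad \mu(r)=\frac1{Lr},\qquad
\theta=\prod_{r\in\cP}\frac r{r+1}\sim1,\qquad\theta_n=\frac{\theta L^n}{n!}.
\]
Then $\mu$ is a probability measure on $\cP$ with $\max\mu=y^{-1+o(1)}$, and $\theta_n^{-1}\le V$ for $n\le2k$.

Let $\cA(N)$ be the set of primitive Gaussian integers (those with coprime real and imaginary parts) such that $N<|z|^2\le2N$. It has about $6N/\pi$ members, and $\E_z$ denotes an average over it. Given $z\in\cA(N)$ and an integer $|d|\le H$, there is at most one $z'\in\cA(N)$ with
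\[
\Im(\bar zz')=d,\qquad\Re(\bar zz')>0.
\]
Indeed, two solutions differ by an integer multiple of $z$, while $0.7<\Re(z'/z)<1.42$. We write $z'=\sigma_dz$. Thus $\sigma_d$ is a partially defined injection with inverse $\sigma_{-d}$. Terms in which it is undefined are taken to be zero.

For $z\in\cA(N)$ let $z^*\in\Z[i]$ be determined by $\Im(\bar zz^*)=1$ and $\xi=\Re(z^*/z)\in[0,1)$, and let $\rho=|z|^2/N$. For $v=(a,b)\in\Z^2$ put $z_v=az+bz^*$, so that $\Im(\bar z_vz_{v'})=\det(v,v')$. If $v$ is primitive, $[v]_r$ denotes its class in $\PL$.

We describe the neighbourhood of a random $z$ by the following \emph{model}. Choose $(\rho,\xi)\in(1,2]\times[0,1)$ and points $\omega_r\in\PL$, for $r\in\cP$, uniformly and independently. A \emph{position} is a primitive $v=(a,b)$ with
\[
|b|\le H^2,\qquad a+b\xi\in I_\rho:=\bigl(\rho^{-1/2},(2/\rho)^{1/2}\bigr].
\]
Put $P(v)=\{r\in\cP:[v]_r=\omega_r\}$, so that $P(v)=P$ with probability $\theta/d_P$. Let $\sigma_dv$ be the position $v'$, unique if it exists, with $\det(v,v')=d$. The point $z$ itself corresponds to $(1,0)$. The determinant of two distinct positions is non-zero and at most $3H^2$ in size, so it has at most $3M$ prime factors in $\cP$.

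\begin{lem}\label{model}
Suppose that $I\subseteq(1,2]$ and $I'\subseteq[0,1)$ are intervals. Take at most $j+1$ primitive vectors $v_i$, and sets $P_i\subseteq\cP$ with $|P_i|\le M$. The proportion of $z\in\cA(N)$ with $\rho\in I$, $\xi\in I'$ and $P(z_{v_i})=P_i$ for all $i$ differs from the corresponding probability in the model by $O(e^{-M^5})$.
\end{lem}

\begin{proof}
Since $z,z^*$ is a basis of $\Z[i]$, there is a unique $\omega_r(z)\in\PL$ such that $\pi_r\mid z_v$ exactly when $[v]_r=\omega_r(z)$. Unless it is impossible, our event prescribes $\omega_r(z)$ for at most $M^3$ primes and forbids at most $j+1$ values for each other prime. Expand the latter conditions by inclusion--exclusion, stopping at sets of $2M^5$ or of $2M^5+1$ primes. This gives upper and lower bounds with $N^{o(1)}$ terms, which in the model differ by $O(e^{-M^5})$. It therefore suffices to prescribe $\omega_r(z)$ for the primes dividing some $q=d_D=N^{o(1)}$, and to obtain the proportion $|I||I'|\prod_{r\mid q}(r+1)^{-1}+O(N^{-c})$. We use Hooley's method~\cite{Hoo} for roots of quadratic congruences.

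Write $q=q_0q_1$, where $q_0$ contains the primes for which the prescribed point is $(1:0)$. By counting lattice points, the conditions $\rho\in I$, $\pi_r\mid z$ for $r\mid q_0$, and $\pi_r\nmid z$ for $r\mid q_1$ select a proportion $|I|q_1\prod_{r\mid q}(r+1)^{-1}+O(N^{-c})$. For such $z$ define $t$ modulo $q_1$ by $z^*\equiv tz\pmod{\pi_r}$ for $r\mid q_1$. The remaining conditions say that $(\xi-t)/q_1$ lies in a given arc of length $|I'|/q_1$ modulo $1$. This quantity is unchanged if we add a multiple of $z$ to $z^*$. By the Erd\H os--Tur\'an inequality we need only a power saving in $\sum_z e(m(\xi-t)/q_1)$ for $1\le m\le N^{1/100}$, where $e(u)=e^{2\pi iu}$.

Write $z=a+bi$ and $z^*=a'+b'i$, so that $ab'-a'b=1$ and $\xi=b'/b-a/(b|z|^2)$. Factor $b=b_1b_2$, where $b_1$ is composed of primes dividing $q$ and $(b_2,q)=1$. Discarding $O(N^{1-c})$ terms, we may assume that $|b|\ge N^{2/5}$ and $b_1\le N^{1/100}$. Fix $b$, and fix $a$ modulo $b_1q$. Any $b'$ with $ab'\equiv1\pmod b$ may be used, so we can keep $b'$ in a fixed class modulo $b_1q$. Then $a'$ is fixed modulo $q$, and so $t$ is fixed. Up to a constant factor and an error $O(N^{-c})$, the summand is now $e(m\,\overline{ab_1q_1}/b_2)$, the bar denoting the inverse modulo $b_2$. Weil's bound for incomplete Kloosterman sums shows that the sum over $a$ is
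\[
\ll\bigl(1+N^{1/2}/|b_2|\bigr)m^{1/2}|b_2|^{1/2+o(1)}\ll N^{1/3}.
\]
Summing over the $O(N^{0.52})$ choices of $b$ and of the class of $a$ completes the proof.
\end{proof}

Let $W(z)$ be the set of $v=(a,b)$ with $|b|\le H^2$, $a+b\xi>0$ and $z_v\in\cA(N)$. It contains all points reached from $z$ by at most $j+1$ maps $\sigma_d$. Call a function of $z$ \emph{local} if it is a linear combination of indicators of events $\{P(z_{v_i})=P_i\text{ for all }i\}$ as in Lemma~\ref{model}, with coefficients that depend only on $W(z)$ and have absolute sum at most $e^{M^3}$. The empty family of conditions is allowed. We claim that
\begin{equation}\label{local}
\text{the average of a local function is its expectation in the model, up to }O(e^{-M^3}).
\end{equation}
To see this, cut $(1,2]\times[0,1)$ into equal squares of side about $e^{-M^4}$. Note that $|z_v|^2/N=\rho(a+b\xi)^2+O(H^4/N^2)$. Discard the squares close to one of the $O(H^4)$ curves $\rho(a+b\xi)^2=1$ or $2$; they have total area $O(H^6e^{-M^4})$. On each remaining square $W(z)$ is constant and equal to the set of positions. Now apply Lemma~\ref{model} to every square.

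Put $w_s(z)=\theta_{k+s}^{-1}\one[\,|P(z)|=k+s\,]$, and define $w_s(v)$ in the model likewise. We abbreviate $w_1$ to $w$.

\begin{lem}\label{var}
In the model, fix $\rho$ and $\xi$, and let $a_v\ge0$ be indexed by positions. Then
\[
\E\Bigl|\sum_va_v(w(v)-1)\Bigr|^2\ll V\sum_va_v^2+y^{-1/2}\Bigl(\sum_va_v\Bigr)^2.
\]
\end{lem}

\begin{proof}
We have $w\le V$ and $\E w(v)=1+O(k^2\max\mu)$. For $v\ne v'$, the joint law of the events $r\in P(v)$ and $r\in P(v')$ is within $O(r^{-2})$ of the product law if $r\nmid\det(v,v')$, and within $O(1/r)$ otherwise. Hence the covariance of $w(v)$ and $w(v')$ is $O(V^2M/y)$.
\end{proof}

\section{Expressions for the weighted sums}\label{expr}

A \emph{vertex} is a point $z\in\cA(X)$ with $|P(z)|=M$. By~\eqref{local} there are $(1+o(1))\theta_M|\cA(X)|$ vertices. Let $\psi$ be a character modulo $p$, possibly principal, and let $0\le s\le\sqrt k$. If $z,z'$ are vertices and $D=P(z)\cap P(z')$ has $M-k-s$ members, put
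\begin{equation}\label{Ts}
T_s(z,z')=\binom M{k+s}^{-1}\theta_{k+s}^{-1}\,\E_h\,\psi(d_Dh)\,\one[z'=\sigma_{d_Dh}z],
\end{equation}
where $h$ is the product of $s$ primes drawn independently from $\mu$. We call these primes \emph{free}. For other pairs put $T_s(z,z')=0$. For functions $F,G$ bounded by $1$, define
\[
B_s(F,G)=\frac1{\theta_M|\cA(X)|}\sum_{z,z'}F(z)T_s(z,z')G(z').
\]

Suppose that $T_0(z,z')\ne0$. Both $z$ and $z'$ are divisible by $\delta_D=\prod_{r\in D}\pi_r$, so $\bar zz'$ is divisible by its imaginary part $d_D$. Hence
\[
\bar zz'=d_D(x+i),\qquad |z|^2|z'|^2=d_D^2(x^2+1)
\]
for a positive integer $x\le2X\le\exp((\log\log p)^{721})$. Define $\nu(x)$ to be the number of pairs giving rise to $x$, divided by $\binom Mk\theta_k\theta_M|\cA(X)|$. For every character $\chi$ modulo $p$ we then have
\begin{equation}\label{nu}
\sum_x\nu(x)\chi(x^2+1)=B_0(F,F),\qquad\text{where }F(z)=\chi(|z|^2)\text{ and }\psi=\bar\chi^2.
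\end{equation}

For $s\ge1$ it is convenient to divide out the common factor.

\begin{lem}\label{scale}
There are numbers $a_D\ge0$, indexed by the sets $D\subseteq\cP$ of size $M-k-s$, with sum $1+o(1)$, such that
\[
B_s(F,G)=\sum_Da_D\,\E_h\,\psi(d_Dh)\,\E_{n\in\cA(X/d_D)}\,w_s(n)F(\delta_Dn)\,w_s(\sigma_hn)G(\delta_D\sigma_hn)+O(y^{-1/2}).
\]
\end{lem}

\begin{proof}
Substitute $z=\delta_Dn$ and $z'=\delta_D\sigma_hn$. For all but a proportion $O(M/y)$ of $n$, both $n$ and $\sigma_hn$ are coprime to $d_Dh$. In that case $z,z'$ are vertices with $P(z)\cap P(z')=D$ precisely when $w_s(n)w_s(\sigma_hn)\ne0$. The coefficient is
\[
a_D=\frac{\theta_{k+s}|\cA(X/d_D)|}{\binom M{k+s}\theta_M|\cA(X)|}=(1+o(1))\,|D|!\prod_{r\in D}\mu(r).\qedhere
\]
\end{proof}

The link between $B_0$ and the other sums is given by

\begin{thm}\label{compare}
Suppose that $1\le J\le\sqrt k$. Then, uniformly in $\psi$ and in $F,G$ bounded by $1$,
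\[
\sum_{s=0}^J(-1)^s\binom JsB_s(F,G)\ll k^{-cJ}.
\]
\end{thm}

\section{Operator inequalities; proof of Theorem~\ref{compare}}\label{comp}

Write $U=\sum_s(-1)^s\binom JsT_s$. In the model, a \emph{state} is a pair $(v,P)$, where $v$ is a position and $P$ is any subset of $\cP$ of size $M$. We do not require $P=P(v)$. Formula~\eqref{Ts} defines $U$ on pairs of states as well.

A \emph{move} of type $(s,\pm)$ from $(v,P)$ consists of a uniformly random $D\subseteq P$ of size $M-k-s$, together with $s$ free primes with product $h$. It lands at $\sigma_{\pm d_Dh}v$, if this is defined. Put $\beta=k^{-20k}$. Call the state \emph{good} if, for every type, every $r\in\cP$ and every class in $\PL$, the probability that $r\notin D$ and the move lands in that class is at most $\beta$. The same definition applies to a vertex $z$, with $P=P(z)$.

\begin{lem}\label{good}
All but a proportion $O(y^{-1/2})$ of the vertices are good.
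\end{lem}

\begin{proof}
By~\eqref{local} it suffices to bound, for fixed $P$, the probability over $(\rho,\xi)$ that $((1,0),P)$ is not good. Fix a type and take three independent moves, with determinants $d_1,d_2,d_3$. Call the triple \emph{generic for $r$} if $r\nmid d_1d_2d_3$, some prime divides $d_1$ but not $d_2$, and some prime divides $d_1$ and $d_2$ but not $d_3$. A move with $r\notin D$ can spoil this only if all the primes that it removes from $P$ were removed by earlier moves of the triple, or if one of its free primes lies in $P\cup\{r\}$. This has probability at most $(4k/M)^k+y^{-1/2}\le\beta/2$. Thus, if goodness fails at $r$, then with probability at least $\beta^3/8$ the triple is generic for $r$ and lands in a single class modulo $r$.

Now fix $r$ and a generic triple, and let $\xi$ vary. The landing points are $(a_i,d_i)$, where $a_i=\lceil-d_i\xi\rceil+\iota_i$ with $\iota_i\in\{0,1\}$. Fix the $\iota_i$. We must have
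\[
a_2d_1\equiv a_1d_2,\qquad a_3d_1\equiv a_1d_3\pmod r,
\]
and these conditions have period $1$ in $\xi$. Let $q\in\cP$ divide $d_1$ and $d_2$ but not $d_3$, and replace $\xi$ by $\xi+t/q$, where $0\le t<q$. For $i=1,2$ this subtracts $td_i/q$ from $a_i$, so the first congruence is unchanged. The numbers $n_t=qa_3(\xi+t/q)+td_3$ run through $q$ consecutive integers, and the second congruence becomes $n_td_1\equiv qa_1(\xi)d_3\pmod r$. This holds for at most two values of $t$. The same argument, with a prime dividing $d_1$ but not $d_2$, applies to the first congruence. Hence both hold with probability $O(y^{-2})$. Summing over $r$ and the types, and using Markov's inequality, we obtain the bound $O(k\beta^{-3}/y)$.
\end{proof}

Fix $\rho$ and $\xi$. Give the state $(v,P)$ the mass $M!\prod_{r\in P}\mu(r)$, and on the resulting $L^2$ space define
\[
(\cU G)(v,P)=\sum_{(v',P')}U\bigl((v,P),(v',P')\bigr)\frac{\theta}{d_{P'\setminus P}}\,G(v',P').
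\]
Apart from the factors $(-1)^s\binom Js$ and $\psi$, the term $s$ of this operator makes a move of type $(s,+)$ and adjoins to $D$ a further $k+s$ primes drawn independently from $\mu$. The outcome is discarded unless these are distinct and outside $P$. The adjoint $\cU^*$ has the same description, with type $(s,-)$ and with $\bar\psi$.

\begin{lem}\label{step}
Suppose that $Q,Q'\subseteq\cP$ are disjoint and $n=|Q|+|Q'|$. Let $F$ and $G$ be supported on the states for which $P\cap(Q\cup Q')$ equals $Q$ and $Q'$ respectively. Then
\[
|\langle F,\cU G\rangle|\le2k^{3n-J/5}\,\|F\|\,\|G\|\prod_{r\in Q\cup Q'}\mu(r)^{1/2}.
\]
\end{lem}

\begin{proof}
Regard $F$ and $G$ as functions of $v$ and $(t_1,\dots,t_M)\in\cP^M$, with the measure $\mu^M$, which are symmetric in the $t_i$ and vanish when two of them coincide. For a set $S$ of coordinates let $E_S$ average over those coordinates, and let $\nabla_S=\prod_{i\in S}(1-E_{\{i\}})$. Put $C=\{1,\dots,k\}$ and $C'=\{k+1,\dots,k+J\}$. Define a contraction $\Phi$ by $(\Phi G)(v,\mathbf t)=\psi(d)G(\sigma_dv,\mathbf t)$, where $d=t_{k+1}\cdots t_M$. If for the moment we allow the new primes to lie in $P$, our bilinear form is
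\begin{equation}\label{tele}
\sum_{S\subseteq C'}(-1)^{|S|}\langle E_{C\cup S}F,\Phi E_{C\cup S}G\rangle
=\sum_{S\subseteq C'}\langle E_{C\cup S}\nabla_{C'\setminus S}F,\Phi E_C\nabla_SG\rangle.
\end{equation}
Here we have used $\Phi-E\Phi E=(1-E)\Phi+E\Phi(1-E)$ in each coordinate of $C'$.

As $S'$ runs over the subsets of $C\cup S$ of size $|S|$, the functions $E_{(C\cup S)\setminus S'}\nabla_{S'}G$ are mutually orthogonal projections of $G$. By symmetry they have equal norms. Therefore
\[
\|E_C\nabla_SG\|^2\le\binom{k+|S|}{|S|}^{-1}\|G\|^2\le(J/k)^{|S|}\|G\|^2,
\]
and similarly for $F$. So~\eqref{tele} is at most $(4J/k)^{J/2}\|F\|\|G\|$ in modulus.

To use the conditions on the supports, split $F$ and $G$ according to the coordinates occupied by the primes of $Q$ and of $Q'$. Let $\Lambda$ be the set of these coordinates, so that $|\Lambda|\le n$. A term on the left of~\eqref{tele} vanishes unless $\Lambda\subseteq C\cup S$. Thus at most $(2k)^n$ pairs of pieces matter, and we may apply $E_\Lambda$ to both pieces. By Cauchy's inequality this gains a factor $\mu(r)^{1/2}$ for each $r\in Q\cup Q'$. The resulting functions are symmetric in the other coordinates, so the argument above applies with $C\setminus\Lambda$ and $C'\setminus\Lambda$. If $n\le k/2$, it gives the factor $(8J/k)^{|C'\setminus\Lambda|/2}\le k^{n-J/5}$. If $n>k/2$, the trivial factor $2^J$ is at most $k^{n-J/5}$.

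It remains to remove the outcomes in which a new prime lies in $P$. Such a prime is not in $Q'$. Given the old state and the coordinates occupied by $Q'$, the event therefore has probability at most $2kM\max\mu$. By Cauchy's inequality these outcomes contribute at most $2^J(2k)^ny^{-1/3}\|F\|\|G\|\prod\mu(r)^{1/2}$, which is acceptable.
\end{proof}

\begin{lem}\label{trace}
Let $U_0$ be the restriction of the matrix $U$ to the good vertices. Then
\[
\operatorname{tr}\,(U_0^*U_0)^{j/2}\le Xk^{-cJj}.
\]
\end{lem}

\begin{proof}
The diagonal entry at $z$, extended by zero to all of $\cA(X)$, is a local function. We may therefore work in the model, with $\rho$ and $\xi$ fixed. The expectation is a sum over closed walks $\gamma=(v_i,P_i)_{0\le i\le j}$ of good states, with $v_0=v_j=(1,0)$ and $P_0=P_j$. Each walk contributes its product of matrix entries multiplied by $\prod_{r\in\cP}p_r$. Here $p_r$ is the probability that $[v_i]_r=\omega_r$ exactly when $i$ lies in $S_r=\{i:r\in P_i\}$.

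Let $n_r$ be the number of maximal runs of consecutive integers in $S_r$. The class $[v_i]_r$ is constant along each run, since $r$ divides the determinants of the steps within it. Define $\Delta_r$ by
\[
p_r=r^{-n_r}(1+1/r)^{-j-1}(1+\Delta_r).
\]
Let $\Omega(\gamma)$ be $\theta/d_{P_0}$ times the product along $\gamma$ of the kernels of $\cU^*$ and $\cU$, taken alternately. The expectation is then $\sum_ng_n$, where
\[
\sum_ng_nt^n=\sum_\gamma\Omega(\gamma)\prod_{r\in\cP}\bigl(1+t^{\max(1,n_r)}\Delta_r\bigr).
\]
Let $m_r$ count the times $i$ at which $[v_i]_r$ repeats an earlier class. For $n_r\ge1$, let $I_r$ be $1$ if $S_r$ is exactly the set of times at which one particular class occurs, and $0$ otherwise. Then
\begin{equation}\label{Delta}
1+\Delta_r=(1+1/r)^j\times\begin{cases}1-(j-m_r)/r,&\text{if }n_r=0,\\ r^{n_r-1}I_r,&\text{if }n_r\ge1.\end{cases}
\end{equation}
We bound $g_n$ in two ways.

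\smallskip
\emph{First bound.} For non-empty $S\subseteq\{0,\dots,j\}$, let $\tau_r(S)$ be the indicator of the following condition: for $\min S\le i\le\max S$, we have $[v_i]_r=[v_{\min S}]_r$ if and only if $i\in S$. Then $\tau_r(\{0\})=1$ and $m_r=\sum_{|S|=2}\tau_r(S)$. Also $I_r=\sum_S(-1)^{|S\setminus S_r|}\tau_r(S)$, where $S$ is formed by adjoining to $S_r$ at most one time before $\min S_r$ and at most one time after $\max S_r$. So, once $S_r$ is fixed, $\Delta_r$ is a linear combination of the $\tau_r(S)$, whose coefficients have absolute sum at most $3(j+1)^2r^{n_r-1}$.

A factor $\tau_r(S)$ can be inserted in a product of operators without increasing the product of their norms. At time $\min S$, pass to the tensor product with $\ell^2(\PL)$ by the isometry that records $[v]_r$. At each intermediate time, project onto the subspace where the recorded class equals, or differs from, the current class. At time $\max S$, apply the adjoint of the isometry. In between, $\cU$ and $\cU^*$ act trivially on the new factor.

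Now fix $P_0$, the set $Q$ of primes for which $\Delta_r$ is selected in the product, the sets $S_r$ for $r\in Q$, and one $\tau_r(S)$ for each $r\in Q$. Goodness, and the conditions on $P_i\cap Q$, are projections. The sum over $\gamma$ is thus $\theta/d_{P_0}$ times a diagonal entry of a product of operators. Apply Lemma~\ref{step} at each step, to the primes of $Q$ that leave or enter there. Each run has two ends, and at most $2M$ ends occur at the extremities of the walk, where they gain nothing. Hence the diagonal entry has modulus at most
\[
y^M(2k^{-J/5})^j\prod_{r\in Q}\bigl(k^6\mu(r)\bigr)^{n_r}.
\]
There are at most $(j+1)^{2n_r}$ sets $S_r$ with $n_r$ runs, and
\[
3(j+1)^{2n_r+2}r^{n_r-1}\bigl(k^6\mu(r)\bigr)^{n_r}\le k^{190\max(1,n_r)}/r.
\]
Since $\sum_{P_0}\theta/d_{P_0}\le1$ and $\prod_r(1+1/r)\le2$, we obtain
\begin{equation}\label{first}
\sum_nk^{-200n}|g_n|\le2y^M(2k^{-J/5})^j.
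\end{equation}

\emph{Second bound.} We take $t=k$ and insert absolute values. By~\eqref{Delta}, the primes with $n_r=0$ contribute a factor at most $e^{3kjL}\le2^j$. At most $3kj$ primes appear in the walk, so those with $n_r=I_r=1$ contribute a factor at most $2$. A prime with $n_r\ge2$ contributes at most
\[
R_r=k^{3(n_r-1)}\bigl(1+I_rr^{n_r-1}\bigr).
\]
Let $b$ count the primes whose class at time $\min S_r$ also occurs earlier, and $b'$ those whose class at time $\max S_r$ also occurs later. The primes with $n_r=1$ and $I_r=0$ contribute at most $k^{2b+2b'}\le(k^{4b}+k^{4b'})/2$. Reversing the walk interchanges $b$ and $b'$ and preserves $|\Omega(\gamma)|$ and the $R_r$. Therefore
\begin{equation}\label{abs}
\sum_nk^n|g_n|\le2^{j+1}\sum_\gamma|\Omega(\gamma)|\,k^{4b}\prod_{n_r\ge2}R_r.
\end{equation}

We drop the condition that $\gamma$ be closed, and build it step by step. When a prime first appears, declare it either \emph{tracked}, with weight $1/k$, or \emph{untracked}, with weight $1$. Multiply by $k^4$ if it is counted by $b$. An untracked prime receives a weight $k^3$ whenever it starts a further run. A tracked prime $r$ receives $k^4r$ instead, but from its first appearance it must belong to $P_i$ exactly when $[v_i]_r$ is its original class. Summing over the declarations majorises the summand in~\eqref{abs}.

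Fix the history and the type of the next move. Call the move \emph{clean} if it lands neither at an earlier position nor in the original class of a tracked prime outside $D$. As the current state is good, the move is unclean with probability at most $4kj\beta$. (For an earlier position, use its class modulo any prime of $\cP$ outside $P$.)

After a clean move no tracked prime can return, and at most $3Mj$ primes would be counted by $b$. Each of the at most $2k$ draws from $\mu$ then has total weight at most $1+2/k$, giving at most $e^4$ in all. After an unclean move, the set of tracked primes that return is completely determined. Each of them can be placed among the draws in at most $2k$ ways, and so contributes at most $2k\mu(r)k^4r\le k^9$. Every other draw also has total weight at most $k^9$. One step therefore contributes at most
\[
2^J\bigl(e^4+4kj\beta k^{18k}\bigr)\le60\cdot2^J.
\]
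The initial state contributes at most $2^M$. Hence
\begin{equation}\label{second}
\sum_nk^n|g_n|\le2^{M+1}(120\cdot2^J)^j.
\end{equation}

Take the geometric mean of the bounds on $|g_n|$ given by~\eqref{first} and~\eqref{second}, with exponents $1/402$ and $401/402$. Since $y^M=e^{j/2}$, we find that $|g_n|\le k^{-n/2}\bigl(O(2^J)k^{-J/2010}\bigr)^j$. The lemma follows on summing over $n$; the error in~\eqref{local} is negligible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{compare}]
Each row and column of $T_s$ has absolute sum at most $V$. By Lemma~\ref{good} we may replace $U$ by $U_0$, with an error $O(2^JVy^{-1/2})$. Divide the plane into equal sectors of angle about $2H/X$. Each contains $O(H)$ vertices, since the arguments of distinct points of $\cA(X)$ differ by at least $1/(2X)$. Moreover, $U_0$ joins only points of the same or adjacent sectors.

For a sector $I$, let $n_I$ be the number of its vertices, $G_I$ the restriction of $G$ to its good vertices, and $\tau_I$ its contribution to the trace in Lemma~\ref{trace}. The compression of $(U_0^*U_0)^{j/2}$ to $I$ is positive, so has norm at most $\tau_I$. Jensen's inequality for the spectral measure gives $\|U_0G_I\|^2\le n_I\tau_I^{2/j}$. Put $n=\sum n_I$, so that $n\gg\theta_MX\gg X/H$. By H\"older's inequality,
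\[
\|U_0G\|^2\le3\sum_In_I\tau_I^{2/j}\ll n\Bigl(\frac Hn\sum_I\tau_I\Bigr)^{2/j}\ll nk^{-2cJ},
\]
because $H^{1/j}\ll1$. Cauchy's inequality completes the proof.
\end{proof}

\section{Sums with a free prime; proof of Theorem~\ref{weights}(a)}\label{dense}

Let $h$ be a product of fewer than $k$ primes of $\cP$. For $z,z''\in\cA(N)$ put
\begin{equation}\label{K}
K(z,z'')=\sum_{r,r'\in\cP}\mu(r)\mu(r')\psi(r)\bar\psi(r')\,\one[z''=\sigma_{-hr'}\sigma_{hr}z].
\end{equation}
Recall that $z$ is \emph{primary} if $z\equiv1\pmod{(1+i)^3}$. Call $z$ and $z''$ \emph{close} if both are primary, $\Re(\bar zz'')>0$, and $y^{0.99}\le|\Im(\bar zz'')|\le y/50$.

\begin{lem}\label{kernel}
If $\psi$ is non-principal, then $\E_z\sum_{z''}|K(z,z'')|\ll y^{-1/40}$. If $\psi$ is principal and $h=1$, then
\[
\E_z\sum_{z''\text{ close to }z}\max\bigl(0,\,c/y-K(z,z'')\bigr)\ll y^{-1/40}.
\]
\end{lem}

\begin{proof}
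If $z$ and $z''=\lambda z+qz^*$ are primary and $4\mid q$, then $\lambda\equiv1\pmod4$. We retain only this consequence of their being primary. Both sums are then local, and we work in the model.

The terms with $r=r'$ contribute at most $\max\mu$, so assume that $r\ne r'$. The middle point in~\eqref{K} has the form $(a,hr)$. As it is primitive, the last point has the form $(\lambda,hq)$, where $\lambda r-aq=r'$; in particular $q\ne0$. Put $u=\lambda+hq\xi$, so that $0.7<u<1.42$. Then $a+hr\xi=(ur-r')/q$. Apart from the primitivity of the middle point, the kernel at $(\lambda,hq)$ is therefore
\begin{equation}\label{Kq}
\sum_{\substack{r\ne r',\ r'\equiv\lambda r\ (\mathrm{mod}\ q)\\(ur-r')/q\in I_\rho}}\mu(r)\mu(r')\psi(r)\bar\psi(r'),
\end{equation}
which vanishes unless $|q|\le3y$. Ignoring primitivity costs $O(k/y)$. Indeed, given $r$, there are two candidates for $a$, each uniformly distributed modulo $hr$; and $r,r',a$ leave at most two choices for $(\lambda,q)$.

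If $\Psi(\lambda,u)\ge0$ has period $q$ in $\lambda$, a change of variable gives
\[
\int_0^1\sum_{\lambda\in\Z}\Psi(\lambda,\lambda+hq\xi)\,d\xi=\frac1{|q|}\sum_{\lambda\bmod q}\int\Psi(\lambda,u)\,du.
\]
Since $\sum_q1/|q|\ll\log y$, it suffices to evaluate~\eqref{Kq}, for fixed $\rho,u,q$, with an error whose absolute sum over $\lambda\bmod q$ is $O(y^{-1/35})$. Within this error we may replace the condition $r\ne r'$ by $(rr',q)=1$.

Cut $(y,2y]$ into $\lceil y^{1/30}\rceil$ equal intervals. By Lemma~\ref{zero} each has $\mu$-measure $\asymp y^{-1/30}$. The squares $I\times I'$ that meet the boundary of the strip $(ur-r')/q\in I_\rho$ contribute $O(y^{-1/30})$. A square inside the strip contributes
\[
\frac1{\phi(|q|)}\sum_{\kappa\bmod q}\kappa(\lambda)S_I(\kappa)\overline{S_{I'}(\kappa)},\qquad
S_I(\kappa)=\sum_{r\in I\cap\cP}\mu(r)\psi(r)\kappa(r),
\]
where $\kappa$ runs over Dirichlet characters. Call $\kappa$ exceptional if $\psi$ is principal and $\kappa$ is principal or induced by the non-principal character $\chi_4$ modulo $4$. As $p\nmid q$, Lemma~\ref{zero} gives $S_I(\kappa)\ll y^{-1/9}$ for every other $\kappa$. Orthogonality gives $\sum_\kappa|S_{I'}(\kappa)|^2\ll1/L$. By Cauchy's inequality and Parseval's identity, the non-exceptional part has absolute sum $O(y^{-1/9}L^{-1/2})$ over $\lambda$. This is acceptable, since there are $O(y^{1/15})$ squares. The first assertion follows.

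Suppose now that $\psi$ is principal, $h=1$ and $y^{0.99}\le|q|\le y/50$. The strip meets $(y,2y]^2$ in a set of area $\gg|q|y$, and the squares inside it have total measure $\gg|q|/y$. As $(\lambda,q)=1$, the exceptional characters contribute this measure multiplied by $(1+\chi_4(\lambda)\one[4\mid q])/\phi(|q|)$. Under our condition on $\lambda$ this is $\gg1/y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{weights}(a)]
Here $\psi=\bar\chi^2$ is non-principal. Let $s\ge1$. In Lemma~\ref{scale} fix $D$ and all but one of the free primes, and apply Cauchy's inequality in the variable $\sigma_hn$. This produces the kernel~\eqref{K}, and Lemma~\ref{kernel} gives $B_s(F,F)\ll V^2y^{-1/80}$. Theorem~\ref{compare} with $J=\lfloor\sqrt k\rfloor$ now yields
\[
B_0(F,F)\ll k^{-cJ}+2^JV^2y^{-1/80}=o\bigl(e^{-\sqrt k}\bigr),
\]
and we conclude by~\eqref{nu}.
\end{proof}

\section{Quadratic non-residues; proof of Theorem~\ref{weights}(b)}\label{quad}

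In this section $\psi$ is principal, $\eta$ is the quadratic character modulo $p$, and $f(z)=\eta(|z|^2)$. We must show that $f$ is not nearly constant on narrow sectors. We use the method of Matom\"aki and Radziwi{\l}{\l}~\cite{MR}, which J\"arviniemi and Ter\"av\"ainen~\cite{JT} adapted to almost primes in sectors.

Put $Y=100N/y$. For a finitely supported function $F$ on the non-zero Gaussian integers, write
\[
S_F(\varphi)=Y\sum_{\varphi<\arg z\le\varphi+1/Y}F(z),\qquad\widehat F(m)=\sum_zF(z)e^{im\arg z}.
\]
With integrals taken over $\varphi$ modulo $2\pi$, we have
\begin{equation}\label{pars}
\int|S_F|\le\sum_z|F(z)|,\qquad 2\pi\int|S_F|^2=\sum_{m\in\Z}\Bigl(\frac{\sin(m/2Y)}{m/2Y}\Bigr)^2|\widehat F(m)|^2.
\end{equation}
Suppose that $Ny^{-1/2}\le N'\le N$, that $F$ is supported on $N'<|z|^2\le2N'$, and that $|F|\le B/N'$. Then
\begin{equation}\label{crude}
\int|S_F|^2\ll B^2.
\end{equation}
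Indeed, two points whose arguments differ by at most $1/Y$ have determinant $O(N'/Y)$. If $z$ is $g$ times a primitive point, the determinant is a multiple of $g$, and each value occurs $O(g)$ times. So there are $O(N'^2/Y)$ such pairs with non-zero determinant, and there are $O(N'\log N')$ collinear pairs.

\begin{lem}\label{HM}
Suppose that $R^2=N^{1-o(1)}$ and that $\mathcal E$ is a set of $N^{o(1)}$ integers in $[-N,N]$. If $|F|\le1$ and $F$ is supported on $|z|\le R$, then $\sum_{m\in\mathcal E}|\widehat F(m)|^2\ll R^4$.
\end{lem}

\begin{proof}
By duality it suffices to prove that $\sum_{0<|z|\le R}e^{im\arg z}\ll R^{1.99}$ for $0<|m|\le R^{5/2}$. If $|m|\le R^{1/2}$, compare the sum with the corresponding integral, which vanishes; the error is $O(|m|R)$. Otherwise discard the $O(R^{1.99})$ points with $|z|<R^{0.99}$ or $|\sin(3\arg z)|<R^{-0.01}$. Each horizontal row then falls into $O(1)$ intervals. On these the third derivative of $m\arg z$, namely $2m\Im(z^{-3})$, has modulus between $\lambda=2|m|R^{-3.01}$ and $R^{0.04}\lambda$. By van der Corput's estimate~\cite[Thm.~5.11]{Tit}, each interval contributes $O(R^{1.02}\lambda^{1/6}+R^{1/2}\lambda^{-1/6})=O(R^{0.99})$.
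\end{proof}

\begin{lem}\label{sectors}
Let $F=wf/N$ on the primary points of $\cA(N)$, and $F=0$ elsewhere. Then $\int|S_F|=o(1)$, uniformly in $N$.
\end{lem}

\begin{proof}
Fix a large integer $A$. A \emph{block} is the set of primary Gaussian primes whose norm is a prime in $(Z,(1+1/k)Z]$, where $Z$ is a power of $1+1/k$. Let $\mathcal B_0$ and $\mathcal B_1$ be the unions of the blocks whose intervals lie in
\[
[e^{k^2},y^{1/2}]\qquad\text{and}\qquad\bigl[\exp((\log X)^{0.95}),\exp((\log X)^{0.99})\bigr]
\]
respectively. The sums $L_i=\sum_{\varpi\in\mathcal B_i}|\varpi|^{-2}$ tend to infinity. Let $u(z)$ be the number of factorisations $z=\varpi_0\varpi_1\cdots\varpi_An$ with $\varpi_0\in\mathcal B_0$ and $\varpi_1,\dots,\varpi_A\in\mathcal B_1$, divided by $L_0L_1^A$. Expanding the square, as in Tur\'an's method, shows that $(u-1)^2$ has mean $o(1)$ on any disc $|z|\le R$ with $R\ge X^{1/4}$.

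Every $z$ in the support of $w$ is a multiple of some $\delta_D$ with $|D|=k+1$. We have $u(\delta_Dn)=u(n)$, and
\begin{equation}\label{mass}
\theta_{k+1}^{-1}\sum_{|D|=k+1}1/d_D=1+o(1).
\end{equation}
Hence $\sum_z|F(z)||u(z)-1|=o(1)$, and by~\eqref{pars} we may replace $F$ by $Fu$.

Sort the factorisations according to the blocks containing $\varpi_0,\dots,\varpi_A$. Let these have parameters $Z_0,\dots,Z_A$, with product $\Pi$. Replace the condition $z\in\cA(N)$ by the conditions that $n$ be primitive and
\[
N/\Pi<|n|^2\le2(1+1/k)^{-A-1}N/\Pi.
\]
This affects only points within a relative distance $O(A/k)$ of the boundary of the annulus, and the $O(Ne^{-k^2})$ points divisible by a rational prime exceeding $e^{k^2}$. The total change is again $o(1)$. We are left with a combination, with non-negative coefficients of sum $1+o(1)$, of multiplicative convolutions
\[
F'=f_0*f_1*\dots*f_A*G.
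\]
Here $f_i$ is $f$ times the uniform probability measure on the $i$th block, and $G$ is $\Pi wf/N$ restricted to the primary $n$ just described. It suffices to prove that $\int|S_{F'}|^2\ll0.95^{2A}+o(1)$, with an absolute implied constant.

Both $F'$ and $f_1*\dots*f_A*G$ satisfy~\eqref{crude} with $B=V^2$, taking $N'=N$ and $N'=N/Z_0$ respectively. So do their twists by $e^{im\arg z}$. In particular, any $Y$ consecutive integers $m$ contribute $O(V^4)$ to $\sum|\widehat{F'}(m)|^2$, so the terms of~\eqref{pars} with $|m|>N$ contribute $O(V^4Y/N)=o(1)$. The terms with $|\widehat{f_0}(m)|\le e^{-k^{3/2}}$ contribute $O(V^4e^{-2k^{3/2}})=o(1)$. Let $\mathcal E$ be the set of remaining $m$.

Put $t=\lfloor\log N/\log(2Z_0)\rfloor$, and let $b=Z_0^{1-o(1)}$ be the size of the block supporting $f_0$. Products of $t$ primes of this block have norm at most $N$, so their distinct arguments are $1/N$ apart. At most $(2tb)^t$ pairs of $t$-tuples give equal arguments, since the prime factors of a real number must pair off into conjugates. The large sieve therefore gives
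\[
|\mathcal E|e^{-2tk^{3/2}}\le\sum_{|m|\le N}|\widehat{f_0}(m)|^{2t}\ll N(2t/b)^t.
\]
As $\log Z_0\ge k^2$ and $\log t\ll\log k$, it follows that $|\mathcal E|\le N^{o(1)}$. Split $G$ according to $D=P(n)$ and divide by $\delta_D$. Lemma~\ref{HM}, Minkowski's inequality and~\eqref{mass} then give $\sum_{m\in\mathcal E}|\widehat G(m)|^2\ll1$.

Finally, we claim that $|\widehat{f_i}(m)|\le0.95$ for $1\le i\le A$ and $|m|\le N$. For $m=0$ this follows from Lemma~\ref{zero}, applied to $\eta$ and $\eta\chi_4$. For $m\ne0$, put $\zeta=f(\varpi)e^{im\arg\varpi}$. By Lemma~\ref{hecke}, $\zeta^4$ has mean $o(1)$ on the block. If the mean of $\zeta$ is $(1-\epsilon)\zeta_0$ with $|\zeta_0|=1$, then
\[
2-o(1)=\E|\zeta^4-\zeta_0^4|^2\le16\,\E|\zeta-\zeta_0|^2=32\epsilon,
\]
which proves the claim. Thus $\mathcal E$ contributes $O(0.95^{2A})$, as required.
\end{proof}

\begin{lem}\label{change}
Uniformly in $N$, we have
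\[
\E_z\sum_{r\in\cP}\mu(r)\,w(z)w(\sigma_rz)\,\one[f(z)\ne f(\sigma_rz)]\gg1.
\]
\end{lem}

\begin{proof}
Let $w^\pm=w\,\one[f=\pm1]$, and let $S^\pm$ be the sector sums of $w^\pm/N$ over the primary points of $\cA(N)$. A positive proportion of Gaussian integers $n$ are odd, primitive and coprime to every prime of $\cP$, because $L=o(1)$. Counting the primary associates of the points $\delta_Dn$ and using~\eqref{mass}, we find that $\int(S^++S^-)\gg1$. Lemma~\ref{sectors} then gives $\int\min(S^+,S^-)\gg1$, and so $\int S^+S^-\gg1$.

It follows that the sum of $w^+(z)w^-(z'')$, over primary pairs whose arguments differ by at most $1/Y$, is $\gg Ny$. These pairs have determinant at most $y/50$ in size, and those for which it is below $y^{0.99}$ contribute $O(V^2Ny^{0.99})$. The rest are close. By Lemma~\ref{kernel}, with $h=1$,
\begin{equation}\label{two}
\E_z\sum_{z''}w^+(z)w^-(z'')K(z,z'')\gg1.
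\end{equation}

Let $K^w$ be the kernel~\eqref{K} with the extra factor $w(\sigma_rz)$. The rows of $K$ have sum at most $1$, its entries are at most $\max\mu$, and each middle point contributes at most $(\max\mu)^2$ to an entry. By~\eqref{local} and Lemma~\ref{var}, $\E_z\sum_{z''}|K^w-K|^2\le y^{-3/2+o(1)}$. Each row has $O(y)$ non-zero entries, so $\E_z\sum_{z''}|K^w-K|\ll y^{-1/5}$. Hence~\eqref{two} holds with $K^w$ in place of $K$. In other words,
\[
\E_z\,w(z)a^+(z)a^-(z)\gg1,\qquad\text{where }a^\pm(z)=\sum_r\mu(r)w^\pm(\sigma_{-r}z).
\]
By Lemma~\ref{var} again, $a^++a^-\le2$ outside a set of density $O(y^{-1/2})$, and that set contributes $O(V^3y^{-1/2})$. Therefore $\E_z\,w\min(a^+,a^-)\gg1$, which implies the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{weights}(b)]
By~\eqref{nu}, the weight in question is $(B_0(1,1)-B_0(f,f))/2$. By Theorem~\ref{compare} with $J=1$, this is $(B_1(1,1)-B_1(f,f))/2+o(1)$. Since $f(\delta_D)^2=1$, Lemmas~\ref{scale} and~\ref{change} show that it is $\gg1$.
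\end{proof}

\section{A sieving inequality; proof of Theorem~\ref{main}}\label{sieve}

As in the sieve of Cohen, Oliveira e Silva and Trudgian~\cite[\S3]{COT}, we treat one divisor of $p-1$ exactly, here the prime $2$, and sift by the remaining primes. Their inequality truncates inclusion--exclusion at the first order. We truncate later, as in Brun's pure sieve.

For an odd square-free divisor $d$ of $p-1$, let $N_d$ be the total weight of those $x$ for which $x^2+1$ is both a quadratic non-residue and a $d$th power modulo $p$. Then
\[
N_d=\frac1{2d}\sum_{\chi^d=1}\sum_x\nu(x)\bigl(\chi(x^2+1)-\chi\eta(x^2+1)\bigr).
\]
If $\chi$ is non-principal, both $\chi$ and $\chi\eta$ have order greater than $2$. Theorem~\ref{weights} therefore gives
\[
N_1\gg1,\qquad|N_d-N_1/d|\le\exp\bigl(-(\log\log p)^{3/2}\bigr).
\]

Let $\ell$ run over the odd primes dividing $p-1$. There are fewer than $\log p$ of them, so $\sum1/\ell\le\lambda:=2\log\log\log p$. Let $n$ be the least odd integer exceeding $10\lambda$, and let $\omega(d)$ be the number of prime factors of $d$. By Bonferroni's inequalities, the total weight of those $x$ for which $x^2+1$ is a primitive root is at least
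\[
\sum_{\omega(d)\le n}(-1)^{\omega(d)}N_d\ge N_1\Bigl(\prod_\ell\Bigl(1-\frac1\ell\Bigr)-\frac{\lambda^{n+1}}{(n+1)!}\Bigr)-(2\log p)^n\exp\bigl(-(\log\log p)^{3/2}\bigr).
\]
The product is at least $e^{-2\lambda}=(\log\log p)^{-4}$, while $\lambda^{n+1}/(n+1)!\le e^{-10\lambda}$. The last term is $O(1/\log p)$. The total weight is thus positive for large $p$, and Theorem~\ref{main} follows.

\section{A conjecture}

The threshold $p_0$ that our argument would give is far beyond the range of computation, so a proof of Sun's conjecture for every prime seems to need a further idea. We also expect the bound in Theorem~\ref{main} to be far from the truth. Treating the values $x^2+1$ as random residues suggests the following, which we cannot prove.

\begin{conj}
For every $\epsilon>0$ we have $x(p)\ll_\epsilon(\log p)^{1+\epsilon}$.
\end{conj}

\end{document}
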